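# The Rayleigh–Taylor Unstable Manifold and Its Singular Orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-dimensional stratified Euler equations near a fluid at rest whose density increases with height. The linearized spectrum contains a real interval around the origin, so there is no exponential dichotomy. We construct the full local unstable manifold nevertheless. It is a graph over all nearby rearrangements of the density, it is analytic in Lagrangian coordinates, and growing solutions follow it. We then prove that it carries smooth orbits which blow up in finite time. These orbits converge to the equilibrium in every Sobolev norm as $t\to-\infty$, and they stay arbitrarily close to it in $L^2\cap C^\theta$, $\theta<1$, up to the singular time. Both results come from solving the Euler equations as a boundary value problem in time.

## 1. Introduction

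An ideal incompressible fluid of variable density under gravity $g>0$ obeys
$$
\rho_t+v\cdot\nabla\rho=0,\qquad \rho(v_t+v\cdot\nabla v)+\nabla p+g\rho e_2=0,\qquad \nabla\cdot v=0. \tag{1.1}
$$
We work on $\Omega=\mathbb T\times\mathbb R$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$. Our aim is to describe the solutions which issue from a Rayleigh–Taylor equilibrium at $t=-\infty$, and to decide whether they remain smooth.

Unstable manifolds were constructed by Lin and Zeng [13] for the homogeneous Euler equations and by Lin, Wang and Zeng [12] for (1.1). See [15, 16] for capillary waves and other quasilinear equations. The theorem of [12] needs an exponential dichotomy. Its Rayleigh–Taylor application therefore adds a shear flow without critical points, which removes the unstable essential spectrum and leaves a finite-dimensional manifold. The classical problem, with the fluid at rest, has no dichotomy. It is known to be nonlinearly unstable (Hwang and Guo [11]), but that result does not describe the set of unstable solutions.

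A second question is what happens to an unstable manifold beyond the local regime. Singularities of stratified flows have been constructed at a boundary [4] and with external forces [1, 5, 6], the latter following the multiscale method of Córdoba and Martínez-Zoroa [7]. OpenAI [14] obtained unforced blowup for the three-dimensional Euler equations; see [17] for an exposition and [8, 18, 19] for further developments. Those works design suitable initial data. We ask whether a singularity can develop from the equilibrium itself.

**• Equilibrium.** Let $v_0=0$, $\rho_0=\rho_0(x_2)$ and $p_0'=-g\rho_0$, where
$$
0<\rho_-\le\rho_0\le\rho_+,\qquad \rho_0'>0,\qquad |\partial^j\rho_0'|\le C_j\rho_0'\quad(j\ge1). \tag{1.2}
$$
Profiles built from $\tanh$, as in [12], or from $\arctan$ satisfy (1.2), for any layer thickness and density ratio.

**• Linearization.** Let $\mathscr P$ be the $L^2(\rho_0dx)$-orthogonal projection onto solenoidal fields. The linearized displacement satisfies
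$$
w_{tt}=\mathcal Aw,\qquad \mathcal Aw=\mathscr P\big(g\rho_0'\rho_0^{-1}w_2e_2\big).
$$
The operator $\mathcal A$ is self-adjoint and nonnegative. Wave packets of varying inclination show that its spectrum is the whole interval $[0,\sup g\rho_0'/\rho_0]$. Thus there is no gap between unstable growth rates, or between them and zero.

**• Main results.** Put $\langle t\rangle=1-t$ for $t\le0$, and
$$
n=(\rho_0'/\|\rho_0'\|_\infty)^{1/2},\qquad \omega_0=n^{-\beta},\qquad \eta=\beta/4 .
$$
The small constant $\beta>0$ is fixed in Proposition 2.2. Let $H^m_*$ be the Sobolev space with weight $\omega_0$, and define
$$
\mathscr G_\delta=\{\Phi:\ \det\nabla\Phi=1,\ \|\Phi-\mathrm{id}\|_{H^m_*}<\delta\},\qquad \mathcal U_\delta=\{\rho_0\circ\Phi^{-1}:\Phi\in\mathscr G_\delta\}.
$$
All solutions are required to satisfy $(\rho-\rho_0,v,\nabla(p-p_0))\in C^0_tH^3$. An upper bound on a matrix refers to its quadratic form.

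**Theorem 1.1.** *Assume (1.2) and let $m\ge12$ be an integer. There is $C$ such that, for all small $\delta>0$, there is a map $V$ from $\mathcal U_\delta$ to solenoidal fields in $H^m_*$ whose graph*
$$
W^u=\{(\rho,V(\rho)):\rho\in\mathcal U_\delta\}
$$
*has the following properties.*

1. *$\mathscr G_\delta$ is an analytic manifold, and $\mathbf V(\Phi)=V(\rho_0\circ\Phi^{-1})\circ\Phi$ is analytic from $\mathscr G_\delta$ to $H^m_*$. Moreover $\mathbf V(\mathrm{id})=0$ and $D\mathbf V(\mathrm{id})=\mathcal A^{1/2}$.*

2. *The solution with data on $W^u$ exists for all $t\le0$, and*
$$
\|(\rho-\rho_0,v)(t)\|_{H^{m-1}}\le C\delta\langle t\rangle^{-1-\eta},\qquad \nabla^2p(t)\le C\delta\langle t\rangle^{-2}.
$$
*It lies on $W^u$ whenever $\rho(t)\in\mathcal U_\delta$.*

3. *Conversely, let a solution on $(-\infty,0]$ satisfy $v\in L^2_tL^2_x$, and $\nabla^2p\le\rho_-/(8t^2)$ for $t\le t_1<0$. Then it lies on $W^u$ at every $t\le t_1$ with $\rho(t)\in\mathcal U_\delta$. In particular, every solution with $\|\rho-\rho_0\|_{H^3}+\|v\|_{H^m_*}=o(t^{-2})$ lies on $W^u$ for all large $-t$.*

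4. *Every solution with $v\in C^0([0,t_1];H^m_*)$ and $\rho(t)\in\mathcal U_\delta$ on $[0,t_1]$ satisfies there*
$$
\|\sqrt\rho\,(v-V(\rho))(t)\|_{L^2}\le e^{C\delta t}\|\sqrt\rho\,(v-V(\rho))(0)\|_{L^2}.
$$

Thus $W^u$ contains one state above each nearby density configuration. By (4), a perturbation growing at a rate larger than $C\delta$ follows the first-order equation $\rho_t+V(\rho)\cdot\nabla\rho=0$ with a relatively small error. Reversing time, the graph of $-V$ is a stable manifold: every density in $\mathcal U_\delta$ has an initial velocity that returns it to the inverted equilibrium.

**Theorem 1.2.** *Assume (1.2), and fix $W^u$ as above. For any $\epsilon_0>0$ and $\theta\in(0,1)$ there is a solution of (1.1) on $(-\infty,0)$, with $(\rho-\rho_0,v)\in C^0_tH^k$ for every $k$, such that:*

1. *it passes through $W^u$, and $\|(\rho-\rho_0,v)(t)\|_{H^k}=O(|t|^{-1-\eta})$ as $t\to-\infty$, for every $k$;*

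2. *$\limsup_{t\uparrow0}\|\nabla\rho(t)\|_\infty=\infty$ and $\int_{-1}^0\|\nabla v\|_\infty\,dt=\infty$;*

3. *$\sup_{t<0}\|(\rho-\rho_0,v)(t)\|_{L^2\cap C^\theta}\le\epsilon_0$.*

So the global unstable manifold is incomplete, with no boundary and no force other than gravity. On a finite-dimensional unstable manifold, every nontrivial orbit reaches a fixed $L^2$ distance from the equilibrium. Here an orbit can become singular first. We do not claim that this blowup is stable or generic.

The model for Theorem 1.1 is the variational construction of motions asymptotic to a maximum of the potential energy in finite dimensions [10, 2]. In Section 2 we prescribe the Lagrangian map at $t=0$ and solve on $(-\infty,0]$. Hardy's inequality replaces the spectral gap. It allows slow growth of high weighted norms, and interpolation then gives decay of lower norms. Trading regularity for decay is familiar from the porous medium equation [9]. Theorem 1.1 is proved in Section 3.

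Sections 4 and 5 continue the boundary value problem to solutions with large gradients. An upper bound on $\nabla^2p$ makes the action coercive, as in Brenier [3]. We take from [14] the idea of preserving such a bound while adding localized waves with an asymmetric profile, each corrected to an exact solution. Steering a layer by the preceding ones appears in [5]. The additional ingredients here are a linear theory on the infinite time interval, and a cycle of three waves that reproduces the Rayleigh–Taylor equilibrium at a smaller scale.

**Notations.** We write $u^\perp=(-u_2,u_1)$ and $u\times w=u^\perp\cdot w$. The ball of radius $r$ about $0\in\Omega$ is $B_r$. For a weight $\omega(a_2)$, set $\|u\|^2_{H^m_\omega}=\sum_{|\gamma|\le m}\|\omega\partial^\gamma u\|_{L^2}^2$. Constants $C$ may depend on $\rho_0$, $g$ and the orders of differentiation or expansion.

## 2. The stratified Euler equations as a boundary value problem on a half-line

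### 2.1. Lagrangian coordinates

Let $X(t,a)=a+Y(t,a)$, with $\rho\circ X=\rho_0(a_2)$. Set
$$
F=\nabla X,\qquad J=\det F,\qquad G=X_{tt}+ge_2,\qquad H=-\nabla(\rho_0G)F^{-1}.
$$
We use the bracket
$$
\{u,w\}=\partial_1u\,\partial_2w-\partial_2u\,\partial_1w=\operatorname{curl}(u\nabla w)=\operatorname{div}(w\nabla^\perp u)=-\operatorname{div}(u\nabla^\perp w). \tag{2.1}
$$
Then (1.1) becomes the quadratic system
$$
\mathcal E(Y):=\Big(\sum_i\{\rho_0G_i,X_i\},\ J-1\Big)=\mathcal L_0Y+\mathcal Q(Y,Y)=0, \tag{2.2}
$$
where
$$
\mathcal L_0Z=\big(\operatorname{curl}(\rho_0Z_{tt})-g\rho_0'\partial_1Z_2,\ \operatorname{div}Z\big),\qquad 
\mathcal Q(Y,Z)=\Big(\sum_i\{\rho_0Y_{i,tt},Z_i\},\ \{Y_1,Z_2\}\Big).
$$

To see the equivalence in the spaces below, note that $X$ is a local diffeomorphism at bounded distance from the identity, hence a diffeomorphism. The first equation says that $(\rho_0G)\circ X^{-1}+\nabla p_0$ is curl free. This field is square integrable, so its period vanishes and it equals $-\nabla(p-p_0)$ for some $p$. For a solution, $H=(\nabla^2p)\circ X$.

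With $\mathcal B(Y,Z)=\mathcal Q(Y,Z)+\mathcal Q(Z,Y)$, the linearization at any $Y$ is
$$
\mathcal L_YZ=\mathcal L_0Z+\mathcal B(Y,Z)=\big(\operatorname{curl}F^T(\rho_0Z_{tt}+H^TZ),\ \operatorname{div}(JF^{-1}Z)\big). \tag{2.3}
$$

### 2.2. Function spaces

In this section a bar denotes the mean in $a_1$. Fix $c_0\ge1+2\|n'/n\|_\infty$. For $f=\operatorname{div}h$ with $h\in L^2$, put
$$
\mathcal Rf=\bar h_2e_2+(c_0^2\partial_1,\partial_2)(c_0^2\partial_1^2+\partial_2^2)^{-1}\operatorname{div}(h-\bar h).
$$
This depends only on $f$, commutes with derivatives, and satisfies $\operatorname{div}\mathcal Rf=f$. On the $k$-th Fourier mode, $k\ne0$, the kernel of $\mathcal R\operatorname{div}$ is a point mass plus $O(|k|e^{-c_0|k||a_2|})$. Young's inequality gives
$$
\|\mathcal R\operatorname{div}h\|_{H^m_\omega}\le C\|h\|_{H^m_\omega},\qquad \omega=n^r,\quad |r|\le1. \tag{2.4}
$$

For $R=1,2,4,\dots$ let $I_R=\{R\le\langle t\rangle\le2R\}$, and set
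$$
|u|^2_{R,j,E}=\sum_{i\le j}R^{2i-1}\int_{I_R}\|\partial_t^iu\|_E^2\,dt .
$$
For right-hand sides $f=(f_1,f_2)$ and displacements $Z$, define
$$
\begin{aligned}
[f]_{R,m,\omega}&=R^2|\mathcal Rf_1|_{R,2,H^m_\omega}+|\mathcal Rf_2|_{R,4,H^m_\omega}+R|\mathcal Rf_2|_{R,3,H^m_{n\omega}},\\
[Z]_{R,m,\omega}&=|Z|_{R,4,H^m_\omega}+R|Z_2|_{R,3,H^m_{n\omega}}+[\mathcal L_0Z]_{R,m,\omega}.
\end{aligned}
$$
For $m\ge1$, the Banach spaces $\mathcal Y^m$ and $\mathcal X^m$ have norms
$$
\begin{aligned}
\|f\|_{\mathcal Y^m}&=\big\|R^{-\eta}[f]_{R,m,\omega_0}\big\|_{\ell^2_R}+\big\|R^{\eta}[f]_{R,m-1,1}\big\|_{\ell^2_R},\\
\|Z\|_{\mathcal X^m}&=\big\|R^{-\eta}[Z]_{R,m,\omega_0}\big\|_{\ell^2_R}+\big\|R^{\eta}[Z-Z^\infty]_{R,m-1,1}\big\|_{\ell^2_R}+\|Z^\infty\|_{H^{m-1}}.
\end{aligned}
$$
Here $Z^\infty=\lim_{t\to-\infty}Z$ is required to have the form $c(a_2)e_1$. It is a relabeling that preserves $\rho_0$. The subspaces $\mathcal X^m_0$ and $\mathcal Y^m_0$ are defined by $Z(0)=0$ and $f_2(0)=0$.

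By Sobolev embedding,
$$
\big\|\big(Y,\ \langle t\rangle Y_t,\ \langle t\rangle^2Y_{tt},\ \langle t\rangle nY_2\big)(t)\big\|_{C^{m+1}}\le C\|Y\|_{\mathcal X^{m+4}}. \tag{2.5}
$$
For $u\in\mathbb R^2$ we have
$$
HFu\cdot Fu=-\big((u\cdot\nabla)(\rho_0Y_{tt})\big)\cdot Fu-g\rho_0'u_2(u_2+u\cdot\nabla Y_2).
$$
Hence, if $\|Y\|_{\mathcal X^5}\le\delta\le1$, then
$$
HFu\cdot Fu\le C\delta\langle t\rangle^{-2}|u|^2-\tfrac12g\rho_0'u_2^2. \tag{2.6}
$$

**Lemma 2.1.** *Let $m\ge1$.*

1. *All iterated commutators of $\partial_2$ with $\mathcal L_0$ are bounded from $\mathcal X^m$ to $\mathcal Y^m$. Moreover $\|Z\|_{\mathcal X^{m+1}}\simeq\|Z\|_{\mathcal X^m}+\|\nabla Z\|_{\mathcal X^m}$, and likewise for $\mathcal Y^{m+1}$.*

2. *$\|\mathcal Q(Y,Z)\|_{\mathcal Y^m}+\|\mathcal Q(Z,Y)\|_{\mathcal Y^m}\le C\|Y\|_{\mathcal X^{m+4}}\|Z\|_{\mathcal X^m}$. The same holds if $\rho_0$ is replaced in $\mathcal Q$ by one of its derivatives.*

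3. *If $m\ge9$, then $\mathcal Q:\mathcal X^m\times\mathcal X^m\to\mathcal Y^m$ is bounded.*

*Proof.* (1) The commutators are $(\operatorname{curl}(\partial^i\rho_0\,Z_{tt})-g\,\partial^i\rho_0'\,\partial_1Z_2,\ 0)$. The first term is controlled by (2.4). Since $\mathcal L_0Z$ is part of the norm, $(\rho_0'\partial_1Z_2,0)$ is also bounded in $\mathcal Y^m$. It has zero horizontal mean. On such terms multiplication by $c=\partial^i\rho_0'/\rho_0'$ is bounded, because
$$
c\operatorname{div}h=\operatorname{div}\big(ch-e_1\partial_1^{-1}(c'h_2)\big)\quad\text{when }\bar h=0 .
$$
The norm equivalences follow.

(2) By (2.1), the derivative in each bracket can be put on $Y$. In the second component, the factor $Rn$ is always assigned to the vertical displacement. Thus (2.4) gives
$$
[\mathcal Q(Y,Z)]_{R,0,\omega}+[\mathcal Q(Z,Y)]_{R,0,\omega}\le C[Y]_{R,3,1}[Z]_{R,0,\omega}.
$$
Now use the Leibniz rule, the bound $\sup_R[Y]_{R,m+3,1}\le C\|Y\|_{\mathcal X^{m+4}}$, and $\mathcal Q(Y^\infty,Z^\infty)=0$.

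(3) Differentiate up to $m-1$ times. Apply (2) at level one, placing the factor with fewer derivatives in $\mathcal X^5$. ∎

### 2.3. Linearization at the equilibrium

**Proposition 2.2.** *If $\beta>0$ is small, then $\mathcal L_0:\mathcal X^m_0\to\mathcal Y^m_0$ is an isomorphism for every $m\ge1$.*

A nonzero end value $Z(0)\in H^m_*$ compatible with $f_2(0)$ is handled by subtracting $e^tZ(0)$.

*Proof.* Write $Z=u+w$ with $u=\mathcal Rf_2$. Then $w$ is solenoidal, $w(0)=0$, and the equation is
$$
\rho_0w_{tt}-g\rho_0'w_2e_2+\nabla\pi=h+g\rho_0'u_2e_2,\qquad h=(\mathcal Rf_1)^\perp-\rho_0u_{tt}. \tag{2.7}
$$

*Step 1: weighted energy.* Since $\bar w_2=0$, we may define
$$
\mathcal Tw=\omega_0^2w-e_1\partial_1^{-1}\big((\omega_0^2)'w_2\big).
$$
This is a bijection on compactly supported solenoidal fields; the inverse is the same formula with $\omega_0^{-1}$ in place of $\omega_0$. Test (2.7) with $-\langle t\rangle^{1-2\eta}\mathcal Tw$. The left side becomes
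$$
\iint\omega_0^2\langle t\rangle^{1-2\eta}\Big(\rho_0|w_t|^2+\eta(1-2\eta)\rho_0\frac{|w|^2}{\langle t\rangle^2}+g\rho_0'w_2^2\Big), \tag{2.8}
$$
up to an error bounded by
$$
C\beta\int\langle t\rangle^{1-2\eta}\|\omega_0w_t\|_{L^2}\big(\|\omega_0w_t\|_{L^2}+\langle t\rangle^{-1}\|\omega_0w\|_{L^2}\big)\,dt .
$$
Since $\beta^2\ll\eta$ for small $\beta$, the error is at most half of (2.8). This fixes $\beta$.

The right side of (2.7) is a bounded functional for the norm defined by (2.8), so the Lax–Milgram theorem gives a solution. By (1.2), differentiating the coefficients in $a_2$ produces forms bounded in the same norm. Difference quotients and induction therefore bound (2.8) for $\partial^\gamma w$, $|\gamma|\le m$, by $C\|f\|_{\mathcal Y^m}^2$. Uniqueness follows from the unweighted energy identity.

*Step 2: time derivatives.* For $\omega\in\{1,\omega_0\}$ and $l\le m$, we claim
$$
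|w|_{R,4,H^l_\omega}+R|w_2|_{R,3,H^l_{n\omega}}\le C\sum_{R'\in\{R/2,R,2R\}}\big(|w|_{R',0,H^l_\omega}+[f]_{R',l,\omega}\big). \tag{2.9}
$$
For $R\ge2$, apply $\partial_t^j\partial^\gamma$ to (2.7), for $j\le3$. Test with $-\chi^2\mathcal T\partial_t^j\partial^\gamma w$, using nested time cutoffs $\chi$ at scale $R$, and omit $\mathcal T$ if $\omega=1$. For $j\ge1$, integrate the term containing $h$ by parts once in time.

This bounds $\partial_t^{j+1}w$ and $n\partial_t^jw_2$ in terms of $R^{-1}\partial_t^jw$, $n\partial_t^ju_2$ and $\partial_t^{j-1}h$, with $Rh$ in place of the last term when $j=0$. Induction on $j$ and $|\gamma|$ proves (2.9). For $R=1$, omit $R'=1/2$ and test at fixed time with $\mathcal T\partial_t^j\partial^\gamma w_{tt}$, $j\le2$.

Steps 1 and 2 bound the first term of $\|Z\|_{\mathcal X^m}$.

*Step 3: decay.* Let $\tilde w=w-\bar w$. We have $\partial_1w_1=-\partial_2w_2$ and $1=(n\omega_0)^\beta\omega_0^{1-\beta}$. Hölder's inequality gives
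$$
\|\tilde w\|_{H^{m-1}}\le C\|w_2\|_{H^m}\le C\|w_2\|_{H^m_{n\omega_0}}^{\beta}\|w_2\|_{H^m_{\omega_0}}^{1-\beta}.
$$
Therefore $R^{\beta-\eta}|\tilde w|_{R,0,H^{m-1}}\in\ell^2$, and $\beta-\eta\ge\eta$. Estimate (2.9) also holds for $\tilde w$. With $l=m-1$ and $\omega=1$, it gives the required decay of $\tilde w$.

Finally, $\bar w=\bar w_1e_1$ satisfies $\rho_0\bar w_{1,tt}=\bar h_1$, and $\bar w_t\in L^2_tH^m$. Since $R^{2+\eta}|h|_{R,2,H^{m-1}}\in\ell^2$, integrating twice from $-\infty$ gives the limit $Z^\infty$ and the remaining bounds. ∎

## 3. The local unstable manifold: proof of Theorem 1.1

**Lemma 3.1.** *Suppose two solutions on $(-\infty,t_0]$ have the same density at $t_0$. If both satisfy $v\in L^2_tL^2_x$ and $\nabla^2p\le h(t):=\rho_-/(8(t-t_0)^2)$, then they coincide.*

*Proof.* Let $X,X'$ be the lifted flows, normalized to be the identity at $t_0$. Put $\varrho=\rho(t_0)$ and $Z=X'-X$. Adding the Taylor inequalities for the two pressures gives
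$$
(p-p')(X')-(p-p')(X)\le\varrho Z\cdot Z_{tt}+h|Z|^2 .
$$
The left side has integral zero. For a compactly supported function in place of $p-p'$, this follows from area preservation. Gradients of such functions approximate $\nabla(p-p')$ in $H^3$, and Taylor's formula with $Z\in L^2$ justifies the limit.

Integrating over $[t,t_0]$ and using Hardy's inequality, we obtain
$$
\frac12\int_t^{t_0}\!\!\int\varrho|Z_t|^2\le-\int\varrho\,Z\cdot Z_t\,(t).
$$
Now $\|Z(t)\|_{L^2}=O(|t|^{1/2})$, while $\liminf_{t\to-\infty}|t|^{1/2}\|Z_t\|_{L^2}=0$. Hence $Z=0$. ∎

*Proof of Theorem 1.1.* The map $Y^0\mapsto Y^0+\mathcal R\{Y^0_1,Y^0_2\}$ is an analytic diffeomorphism near $0$ in $H^m_*$. Its value $w^0$ is solenoidal exactly when $\det(I+\nabla Y^0)=1$. This gives a chart of $\mathscr G_\delta$.

For small solenoidal $w^0$, consider
$$
\mathcal L_0Y=-\mathcal Q(Y,Y),\qquad Y(0)=w^0-\mathcal R\{Y_1,Y_2\}(0).
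$$
Proposition 2.2, Lemma 2.1(3) and the implicit function theorem give a solution depending analytically on $w^0$. Thus each $\Phi\in\mathscr G_\delta$ is the value at $t=0$ of a solution $X^\Phi=\mathrm{id}+Y$ with $\|Y\|_{\mathcal X^m}\le C\delta$.

We have $v\circ X=Y_t$ and $(\rho-\rho_0)\circ X=\rho_0(a_2)-\rho_0(a_2+Y_2)$. So the estimates in (2) follow from the definition of $\mathcal X^m$, (1.2) and (2.6).

Set $\mathbf V(\Phi)=X^\Phi_t(0)$. By Lemma 3.1, $\mathbf V(\Phi)\circ\Phi^{-1}$ depends only on $\rho_0\circ\Phi^{-1}$, which defines $V$. The same lemma gives the invariance in (2) and the first assertion of (3).

For the second assertion of (3), the elliptic equation for the pressure gives $\|\nabla(p-p_0)\|_{H^3}=o(t^{-2})$, and $\nabla^2p_0\le0$. Since $\|v\|_{H^m_*}$ is integrable, the flow can be normalized at $t=-\infty$. It then tends to the identity in $H^m_*$, and $\rho\circ X=\rho_0$. Hence $\rho(t)\in\mathcal U_\delta$ for large $-t$.

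The finite-energy solution of $\mathcal L_0Z=0$ with $Z(0)=w^0$ is $e^{t\mathcal A^{1/2}}w^0$. This completes the proof of (1).

To prove (4), choose labels near a given time so that $X(t)\in\mathscr G_\delta$, and put $r=X_t-\mathbf V(X)$. By invariance, $D\mathbf V(X)\mathbf V(X)$ is the acceleration of a solution with configuration $X$. Its difference from $X_{tt}$ is therefore a pressure term, which is $L^2(\rho_0da)$-orthogonal to $r$. Consequently
$$
\frac12\frac d{dt}\int\rho_0|r|^2=-\int\rho_0\,r\cdot D\mathbf V(X)r .
$$
Here $D\mathbf V(X)r=Z_t(0)$, where $Z\in\mathcal X^m$ solves the homogeneous linearized equation along the orbit through $X$, with $Z(0)=r$. By (2.3), (2.6) and Hardy's inequality,
$$
\int\rho_0Z(0)\cdot Z_t(0)=\iint\big(\rho_0|Z_t|^2-HZ\cdot Z\big)\ge-C\delta\|r\|_{L^2}^2 .
$$
Gronwall's inequality proves (4). ∎

## 4. Solutions with large gradients

Fix $T\ge1$. From now on constants are independent of $T$ and of a large parameter $M\ge\max(T,2)$. Multiplicative constants are absorbed into powers $M^C$.

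### 4.1. Linearization with polynomial bounds

Let $\chi_0$ be a cutoff equal to one on $[-T,0]\times B_1$ and supported in $\mathcal K=[-2T,0]\times\overline{B_2}$, with derivatives bounded independently of $T$. Call $Y\in\mathcal X^{12}$ **$\delta$-admissible** if $\|(1-\chi_0)Y\|_{\mathcal X^{12}}\le\delta$ and
$$
H\le\delta\langle t\rangle^{-2},\qquad |J-1|+\langle t\rangle|J_t|\le\delta\qquad\text{on }\mathcal K .
$$

**Proposition 4.1.** *There is $\delta_1>0$ with the following property. If $m\ge1$, $Y$ is $\delta_1$-admissible and $\|Y\|_{\mathcal X^{m+4}}\le M$, then $\mathcal L_Y:\mathcal X^m_0\to\mathcal Y^m_0$ has an inverse of norm at most $M^{C}$.*

*Proof.* Write $Y^s=(1-\chi_0)Y$ and $Y^c=\chi_0Y$.

*Step 1: the small part.* Give $\mathcal X^m$ the equivalent norm $\sum_{|\gamma|<m}r^{|\gamma|}\|\partial^\gamma Z\|_{\mathcal X^1}$, and do the same for $\mathcal Y^m$. By Lemma 2.1(1), for small $r$ the norm of $\mathcal L_0^{-1}$ is at most twice its norm at level one. By Lemma 2.1(2), the norm of $\mathcal B(Y^s,\cdot)$ is at most $C'\delta_1+rM^C$, with $C'$ independent of $m$.

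Take $\delta_1$ small and $r$ a large negative power of $M$. A Neumann series then inverts $\mathcal L_{Y^s}$ with a polynomial bound.

*Step 2: energy solutions.* Let $\mathcal H$ be the space of fields vanishing at $t=0$, with
$$
\|w\|_{\mathcal H}^2=\iint|w_t|^2+\langle t\rangle^{-2}|w|^2+n^2w_2^2 .
$$
It contains $\mathcal X^1_0$. By (2.5), multiplication by $F/J$ is an automorphism of $\mathcal H$.

Put $u=\mathcal Rf_2$ and $Z=F(u+w)/J$ with $w$ solenoidal. By (2.3), the equation $\mathcal L_YZ=f$ means that
$$
\mathfrak a(u+w,w')=-\iint(\mathcal Rf_1)^\perp\cdot w'
$$
for all solenoidal $w'\in\mathcal H$, where
$$
\mathfrak a(w,w')=\iint\rho_0(Fw/J)_t\cdot(Fw')_t-J^{-1}HFw'\cdot Fw .
$$
By (1.2) and (2.5), this form is bounded on $\mathcal H$ by $M^C$. The same is true after up to $m$ spatial differentiations of its coefficients.

Use admissibility on $\mathcal K$, (2.6) outside $\mathcal K$, and Hardy's inequality for $Fw/J$. For small $\delta_1$ they give
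$$
\mathfrak a(w,w)\ge c\iint|(Fw/J)_t|^2+c\iint_{\mathcal K^c}n^2w_2^2\ge M^{-C}\|w\|^2_{\mathcal H}.
$$
So there is a unique solution in $\mathcal H$. Translations preserve solenoidal fields, so difference quotients bound its first $m$ spatial derivatives in $\mathcal H$.

The coefficient of $w_{tt}$ in the equation is the Leray projection of $\rho_0F^TF/J$. It is invertible on solenoidal $H^m$ fields with a polynomial bound, again by positivity and commutation. Solving for $w_{tt}$ and differentiating twice in time gives
$$
\|Z\|_{H^4(-2T,0;H^m)}\le M^C\|f\|_{\mathcal Y^m}.
$$

*Step 3: conclusion.* We have $\mathcal L_{Y^s}Z=f-\mathcal B(Y^c,Z)$. Since $Y^c$ is supported in $\mathcal K$, Step 2 bounds the right side in $\mathcal Y^m_0$. Step 1 provides a solution of this equation in $\mathcal X^m_0$. It equals $Z$, because the uniqueness argument of Step 2 applies also to $Y^s$. ∎

A solution $Y$ of (2.2) has **size $M$** if $Y(0)$ is supported in $\overline{B_1}$ and
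$$
\|Y\|_{\mathcal X^{12}}\le M^{13},\qquad 1+\|Y(0)\|_{C^j}\le M^{2b_j}\quad(j\ge0).
$$
The absolute constants $b_j$ are those of (4.6) below.

**Lemma 4.2.** *A $\delta_1$-admissible solution of size $M$ satisfies $\|Y\|_{\mathcal X^m}\le M^{C(m)}$ for every $m$.*

*Proof.* Suppose this holds for some $m\ge12$. Apply $\partial^\gamma$ to (2.2), with $|\gamma|=m-1$. Then $\mathcal L_Y\partial^\gamma Y$ is a sum of commutators and quadratic terms in which each factor carries at most $m-2$ of these derivatives.

In each quadratic term one factor lies in $\mathcal X^2$ and the other in $\mathcal X^6$. Lemma 2.1 therefore bounds the sum in $\mathcal Y^2$ by $M^C$. Proposition 4.1 at level two, together with uniqueness at level one, bounds $\partial^\gamma Y$ in $\mathcal X^2$. This is the claim for $m+1$. ∎

### 4.2. Adding a wave

Let $Y$ be a $\delta_1$-admissible solution of size $M$. Take $\tau\in[1/M,T]$ and $e\in\mathbb R^2$ with $|e|^{\pm1}\le M$. Put $y=Fe$ and $\kappa=\partial_e\rho_0$. Differentiating the momentum equation gives
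$$
\rho_0y_{tt}+Hy=-\kappa G .
$$
Hence, for a scalar function $\xi$ and a fixed label $a\in B_1$,
$$
\mathcal D\xi:=y\cdot\big(\rho_0(\xi y)_{tt}+H\xi y\big)=\rho_0(|y|^2\xi_t)_t-\kappa(y\cdot G)\xi . \tag{4.1}
$$

By Hardy's inequality for $\xi y$, the operator $-\mathcal D$ with Dirichlet conditions is coercive on every $[-\tau,t']$ with $t'\le0$. If $t'\ge-3\tau/4$, the solution of the Dirichlet problem is therefore bounded in $H^4_t$ by $M^C$ times the end values and the $H^2_t$ norm of the source. Differentiating in $a$ gives polynomial bounds for derivatives in the label.

Let $\sigma$ solve
$$
\mathcal D\sigma=0,\qquad \sigma(-\tau)=0,\qquad \sigma(0)=1 .
$$
Coercivity implies $\sigma>0$ on $(-\tau,0]$. Moreover
$$
\rho_0(\sigma y)_{tt}+H\sigma y=-q\,\frac{y^\perp}{|y|^2},\qquad q=\kappa\sigma\,y\times G-2\rho_0\sigma_t\,y\times y_t . \tag{4.2}
$$

**Proposition 4.3.** *For each $k\ge12$ there is $B=B(k)\ge10$ with the following property. Let $Y$ be a $\delta$-admissible solution of size $M$, where $\delta+1/M\le\delta_1$. Let $\tau,e$ be as above, $|\alpha|\le M$ and $\ell\in[1/M,1]$. Assume that, for $|a|\le\ell$,*
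$$
\tau\sigma_t\ge B^2(\log M)\,\sigma\ \text{ on }[-\tfrac34\tau,-\tfrac12\tau],\qquad \alpha q\le0\ \text{ on }[-\tfrac34\tau,0]. \tag{4.3}
$$
*Then there is a $(\delta+1/M)$-admissible solution $Y^+$ of size $\lambda=M^B$ such that:*

1. *$Y^+-Y=Z^o+Z^r$, where $Z^o$ is supported in $(-\tau,0]\times B_\ell$ and $\|Z^r\|_{\mathcal X^k}\le\lambda^{-1/2}$.*

2. *At $a=0$, both $F^+-F(I+\alpha\sigma\,e\otimes e^\perp)$ and $G^+-G$ are bounded by $\lambda^{-1/2}$ in $C^1[-\tau,0]$. Also $|\sigma|+|\sigma_t|\le\lambda^{-1}$ on $[-\tau,-\frac34\tau]$.*

3. *$\sup_{t\le0}\|(\rho^+-\rho,v^+-v)\|_{L^2\cap C^{1-1/k}}\le1/M$.*

4. *With the other parameters fixed, $Y^+$ depends continuously on $(Y,\alpha)$, in the topology of $\bigcap_m\mathcal X^m$.*

*Proof.* Put $\varepsilon=1/\lambda$. We choose constants in the order $C_0$, $K$, $B$. Exponents in the bounds $M^C$ may depend on $C_0$ and $K$, but not on $B$.

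*Step 1: the final configuration.* Choose a $2\pi$-periodic function $S$ of mean zero with
$$
S'(0)=1,\qquad -M^{-C_0}\le S'\le1,\qquad \|S\|_{C^j}\le C_jM^{jC_0}. \tag{4.4}
$$
For instance, let $S'$ be a suitably normalized narrow bump minus its mean. Let $S_1$ be a periodic primitive of $S$. Let $\chi$ be a standard cutoff supported in $B_\ell$, with $0\le\chi\le1$ and $\chi(0)=1$.

Write $\varphi=\lambda e^\perp\cdot a$. Let $\Phi$ be the time-one map of the solenoidal field $-\varepsilon^2\alpha\nabla^\perp(\chi S_1(\varphi))$. We shall impose
$$
X^+(0)=X(0)\circ\Phi .
$$

Along this flow the position is $a+\varepsilon u$ and the phase is $\varphi+\varepsilon w$, where $u=w=0$ initially and
$$
\dot u=\alpha(\chi Se-\varepsilon S_1\nabla^\perp\chi),\qquad \dot w=-\alpha S_1\partial_e\chi . \tag{4.5}
$$
The right sides are evaluated at $(a+\varepsilon u,\varphi+\varepsilon w)$. Their Lipschitz constant in $(u,w)$ is at most $\varepsilon M^C\le1$. So $u$ is a smooth function of the independent variables $(a,\varphi,\varepsilon)$, and each derivative is bounded by an absolute power of $M^{C_0}$.

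Since $M^{C_0}\le\lambda$, the chain rule gives absolute constants $b_j$ such that, for every map $\Psi$,
$$
1+\|\Psi\circ\Phi-\mathrm{id}\|_{C^j}\le\lambda^{b_j}\big(1+\|\Psi-\mathrm{id}\|_{C^j}\big). \tag{4.6}
$$

Let $\zeta_j^0(a,\varphi)$ be the Taylor coefficients in $\varepsilon$ of $X(0,a+\varepsilon u)-X(0,a)$. They are supported in $B_\ell$, their derivatives are bounded by $M^C$, and $\zeta_1^0=\alpha\chi S\,y(0)$.

*Step 2: the profiles.* We seek $Z=\sum_{j=1}^K\varepsilon^j\zeta_j(t,a,\varphi)$. Write $\zeta_j=\bar\zeta_j+\tilde\zeta_j$, where the bar now denotes the mean in $\varphi$.

On functions of $(a,\varphi)$ the bracket becomes
$$
\{u,w\}+\varepsilon^{-1}(\partial_eu\,\partial_\varphi w-\partial_\varphi u\,\partial_ew).
$$
Let $\mathcal Q'$ be $\mathcal Q$ formed with the expression in parentheses. The coefficient of $\varepsilon^j$ in $\mathcal E(Y+Z)=0$ is
$$
\partial_\varphi\begin{pmatrix}-y\cdot(\rho_0\partial_t^2+H)\zeta_{j+1}\\ y\times\zeta_{j+1}\end{pmatrix}
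+\mathcal L_Y\zeta_j+\sum_{i+l=j+1}\mathcal Q'(\zeta_i,\zeta_l)+\sum_{i+l=j}\mathcal Q(\zeta_i,\zeta_l)=0 . \tag{4.7}
$$
We solve in the order $\tilde\zeta_1,\bar\zeta_1,\tilde\zeta_2,\bar\zeta_2,\dots$, with $\zeta_j(0)=\zeta_j^0$.

The oscillatory part of (4.7) determines $y\times\tilde\zeta_{j+1}$ by integration in $\varphi$. For the component $\xi y$ of $\tilde\zeta_{j+1}$ along $y$, it prescribes $\mathcal D\xi$. We solve this equation on $[-\tau,0]$, with $\xi(-\tau)=0$ and the required value at $0$. We then multiply $\tilde\zeta_{j+1}$ by a cutoff $\psi(t)$ which vanishes near $-\tau$ and equals one on $[-\frac34\tau,0]$. In particular
$$
\tilde\zeta_1=\alpha\chi S\psi\sigma y .
$$
Every oscillatory source contains an earlier oscillatory factor. Hence all $\tilde\zeta_j$ are supported in $(-\tau,0]\times B_\ell$.

The mean of (4.7) prescribes $\mathcal L_Y\bar\zeta_j$. The mean of $\partial_eu\,\partial_\varphi w-\partial_\varphi u\,\partial_ew$ is $\partial_e\overline{u\,\partial_\varphi w}$. This is a divergence and involves only oscillatory parts. So the source is already known and lies in every $\mathcal Y^m$. Proposition 4.1 gives $\bar\zeta_j$ on $(-\infty,0]$.

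We must check compatibility at $t=0$. The map $X(0)\circ\Phi$ preserves area for every $\varepsilon$ and every constant shift of the phase. Hence the $\zeta_j^0$ satisfy the second component of (4.7). This gives both the compatibility condition for $\bar\zeta_j$ and the correct end value of $y\times\tilde\zeta_{j+1}$.

By Lemma 4.2 and induction, for every $m$,
$$
\|\bar\zeta_j\|_{\mathcal X^m}+\|\tilde\zeta_j\|_{H^4_tH^m_{a,\varphi}}\le M^C .
$$

*Step 3: the time cutoff is harmless.* Let $\Gamma=B^2\log M=B\log\lambda$ and $t_j=-\frac\tau2-\frac{j\tau}{4K}$. We claim that on $[-\tau,t_j]$, before or after the cutoff,
$$
\|\tilde\zeta_j\|_{H^4_tH^m_{a,\varphi}}\le M^Ce^{-c_j\Gamma}, \tag{4.8}
$$
with $c_j>0$ depending only on $j$ and $K$.

Assume this for all indices up to $j$; for $j=0$ there is nothing to assume. On $[-\tau,t_j]$, the normal component of $\tilde\zeta_{j+1}$ and the source $\mathcal D\xi$ then obey a bound of the same form. On that interval,
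$$
\xi=\xi^0+\xi(t_j)\,\sigma/\sigma(t_j),
$$
where $\xi^0$ has zero end values and is small by the Dirichlet estimate.

By (4.3), $\sigma(t_{j+1})/\sigma(t_j)\le e^{-\Gamma/(4K)}$. The Dirichlet estimate on $[-\tau,t_{j+1}]$ therefore makes the second term small there. Interpolation with the polynomial bounds handles derivatives in $(a,\varphi)$, at the cost of halving the exponent. This proves (4.8).

For large $B$, all errors caused by $\psi$ are thus at most $M^C\lambda^{-K}$. The same argument proves the bound on $\sigma$ in (2).

*Step 4: the approximate solution.* Let $E=X(0)\circ\Phi-X(0)-Z(0)$ be the Taylor remainder, and set
$$
Y^a=Y+Z+\psi E .
$$
Then $X^a(0)=X(0)\circ\Phi$, so $\mathcal E(Y^a)\in\mathcal Y^k_0$. For large $B$,
$$
\|Y^a\|_{\mathcal X^{k+4}}\le\lambda^{k+5},\qquad \|\mathcal E(Y^a)\|_{\mathcal Y^k}\le M^C\lambda^{2k+4-K}. \tag{4.9}
$$
Indeed, the uncancelled mean terms have order at least $\varepsilon^{K+1}$ and are bounded in $\mathcal Y^k$ as in Step 2. The rest of the residual is supported in $(-\tau,0]\times B_\ell$, and each derivative costs a factor $\lambda$. It is the divergence of an $L^2$ field, so it has zero integral. Its $\mathcal Y^k$ norm is therefore controlled by its Sobolev norms.

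On $\mathcal K$, with $c=\alpha\chi S'$ and errors $O(\varepsilon M^C)$,
$$
F^a=F+c\,\sigma y\otimes e^\perp,\qquad \nabla(\rho_0G^a)=\nabla(\rho_0G)+c\rho_0(\sigma y)_{tt}\otimes e^\perp .
$$
The terms containing $c$ may be omitted for $t\le-\frac34\tau$. The leading part of $F^a$ has determinant one and maps $e$ to $y$, so its inverse transpose maps $e^\perp$ to $y^\perp$. Hence (4.2) yields
$$
H^a=H+\alpha q\,\chi S'\,\frac{y^\perp\otimes y^\perp}{|y|^2}+O(\varepsilon M^C).
$$
By (4.3) and (4.4), the middle term is at most $M^{-C_0}|\alpha q|$. The polynomial bound on $|\alpha q|$ does not involve $C_0$. Choosing $C_0$ large, and then $K$ and $B$ large, makes $Y^a$ $(\delta+\frac1{2M})$-admissible.

*Step 5: the exact solution.* By Proposition 4.1 and (4.9), $\mathcal L_{Y^a}^{-1}$ has norm at most $\lambda^{C_1}$ at level $k$, with $C_1$ independent of $K$ and $B$. Take $K\ge2C_1+2k+8$ and then $B$ large. The map
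$$
Z'\mapsto-\mathcal L_{Y^a}^{-1}\big(\mathcal E(Y^a)+\mathcal Q(Z',Z')\big)
$$
is then a contraction on the ball of radius $\lambda^{-C_1-2}$ in $\mathcal X^k_0$. Put $Y^+=Y^a+Z'$ with $Z'$ its fixed point.

This solution is $(\delta+1/M)$-admissible. It has size $\lambda$, by (4.6) and $M^2\le\lambda$. Statements (1) and (2) follow from the expansion, with $Z^r=Z'+\sum\varepsilon^j\bar\zeta_j$.

Uniformly in time, $X^+-X$ and its time derivative are $O(\varepsilon M^C)$ in $L^2\cap L^\infty$, and their gradients are $O(M^C)$. The same bounds pass to $\rho^+-\rho$ and $v^+-v$. Interpolation gives (3).

Each linear solution and the fixed point depend continuously on $(Y,\alpha)$. Interpolation with Lemma 4.2 extends this to all orders, proving (4). ∎

## 5. Singular orbits: proof of Theorem 1.2

### 5.1. Rayleigh–Taylor windows

Along the particle $a=0$, define
$$
A(t)=F(t)F(0)^{-1},\qquad \nu=F(0)^{-T}\nabla\rho_0,\qquad N^2=|\nu|\,|G(0)|/\rho_0(0).
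$$
Thus $\nu$ is the final density gradient at that particle, and $N$ is the local growth rate. We say that a solution has an **$L$-window** if $N>0$, $\tau:=L/N\le T$, and
$$
|A_t|+\frac{|G_t|}{|G(0)|}\le\frac N{L^2}\ \text{ on }[-\tau,0],\qquad \Big|\frac{G(0)}{|G(0)|}-\frac\nu{|\nu|}\Big|\le\frac1L . \tag{5.1}
$$
This says that the particle sees an almost motionless inverted stratification for $L$ growth times.

**Lemma 5.1.** *Let $P>0$ and $c$ be continuous on $(-\infty,0]$, with positive limits at $-\infty$. Suppose $(P\sigma')'=c\sigma$ has a positive solution with $\sigma(-\infty)=0$ and $\sigma(0)=1$.*

*Let $l_j\to\infty$. Assume that $P_j-P\to0$ uniformly on $[-l_j,0]$, and that $c_j-c\to0$ uniformly on $[-l_j,-1]$ and in $L^1(-1,0)$. If*
$$
(P_j\sigma_j')'=c_j\sigma_j,\qquad \sigma_j(-l_j)=0,\qquad \sigma_j(0)=1,
$$
*then $\sigma_j'/\sigma_j-\sigma'/\sigma\to0$ and $\sigma_j-\sigma\to0$ uniformly on $[-\frac34l_j,0]$.*

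*Proof.* The function $R_j=P_j\sigma_j'/\sigma_j$ starts from $+\infty$ and solves $R_j'=c_j-R_j^2/P_j$. Put $R=P\sigma'/\sigma$ and fix a large $u_0$. By comparison with constant coefficients, $R_j$ and $R$ lie between two positive constants on $[-\frac78l_j,-u_0]$. There
$$
(R_j-R)'=-P_j^{-1}(R_j+R)(R_j-R)+o(1).
$$
So $R_j-R\to0$ uniformly on $[-\frac34l_j,-u_0]$. Continuous dependence extends this to $[-u_0,0]$. Integrating the logarithmic derivatives gives the last claim. ∎

### 5.2. A cycle of three waves

**Proposition 5.2.** *For each $k\ge12$ there is $D=D(k)\ge2$ with the following property. Let $Y$ be a $\delta$-admissible solution of size $M$ with an $L$-window, where $L\ge D\log M$ and $\delta+3/M\le\delta_1$. Then there is a $(\delta+3/M)$-admissible solution $Y^+$ of size $M^D$ with an $L^2$-window, such that*
$$
|\nu^+|\ge2|\nu|,\qquad \tau^+\le\tau/2 .
$$
*Moreover $Y^+-Y=Z^o+Z^r$, where $Z^o$ vanishes for $t\le-\tau$ and $\|Z^r\|_{\mathcal X^k}\le M^{-2}$. The change in $(\rho,v)$ is at most $3/M$ in $L^2\cap C^{1-1/k}$, uniformly in time.*

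*Proof.* We apply Proposition 4.3 three times on $[-\tau,0]$. The first two waves steer the third, so that at $t=0$ its layers are perpendicular to $G$ and momentarily free of shear.

*Normalization.* Rotate the target coordinates so that $\nu=|\nu|e_2$. Put $s=Nt\in[-L,0]$, and let primes denote $\partial_s$. We specify a wave by $d=F(0,0)e$, always using the original solution $Y$ for this identification. Set
$$
\hat\kappa=\kappa/|\nu|,\qquad \hat G=|\nu|G/(\rho_0N^2).
$$
Then (4.1) and (4.2) read
$$
(|y|^2\sigma')'=\hat\kappa\,(y\cdot\hat G)\,\sigma,\qquad 
\hat q:=\frac q{\rho_0N^2\sigma}=\hat\kappa\,y\times\hat G-2\frac{\sigma'}\sigma\,y\times y' . \tag{5.2}
$$
At $a=0$ we have $\hat\kappa=d\cdot e_2$ and $\hat G=e_2+O(1/L)$. Initially $y=Ad$, with $A=I+O(1/L)$ and $A'=O(L^{-2})$. Each wave multiplies this deformation on the right by $I+\alpha\sigma\,d\otimes d^\perp$.

The numbers $L$, $N^{\pm1}$, $|\nu|^{\pm1}$ and $|F(0,0)^{\pm1}|$ are all at most $M^C$. Before each application of Proposition 4.3, we take $\ell$ to be a large negative power of the current size. We then replace that size by a large power of itself. In this way the variation of the coefficients of (5.2) across $B_\ell$, and the errors in Proposition 4.3(2), are at most $L^{-100}$ in $C^1_s$. So the estimates below hold for all labels in the relevant ball.

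Let $z\in[1,5]$ be a parameter and let $\mu>0$ be small. Below, $o(1)$ refers to the limit $\mu\to0$, $\mu L\to\infty$, uniformly in $z$ and the label. Statements about $\sigma'/\sigma$ and $\hat q$ concern $[-\frac34L,0]$.

For each wave we shall find $\sigma'/\sigma\ge\mu/2$ on $[-\frac34L,-\frac12L]$. We fix $\mu$ small and then take $D$ large. The first condition of (4.3) then holds at all three steps, so only the sign of $\alpha q$ needs checking.

*First wave.* Take
$$
d=(1,-1),\qquad \alpha_1=\mu\,\frac{z-1}{z+1}\ge0 .
$$
The limiting equation is $2\sigma''=\sigma$. Lemma 5.1 gives $\sigma_1'/\sigma_1=2^{-1/2}+o(1)$, and hence $\hat q=-1+o(1)$. Thus $\alpha_1q\le0$. On the whole window,
$$
|\sigma_1|+|\sigma_1'|\le Ce^{s/2}+L^{-100}.
$$

*Second wave.* Take
$$
d=(1,\mu),\qquad \alpha_2=-z/(2\mu).
$$
Now $y=(1,\mu)+O(\mu e^{s/2}+1/L)$ and $y'=O(\mu)$. In the slow time $u=\mu s$, equation (5.2) has
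$$
P=1+o(1),\qquad c=1+O(e^{u/(2\mu)})+o(1).
$$
Lemma 5.1 gives $\sigma_2=e^u+o(1)$ and $\sigma_2'/\sigma_2=\mu(1+o(1))$. Hence $\hat q=\mu(1+o(1))$, and $\alpha_2q\le0$.

*Direction of the third wave.* Take $d=(1,-\mu\vartheta)$ with $\vartheta\in[0,2]$, and put $x=\frac12z(1+\vartheta)\sigma_2$. After the first two waves,
$$
y=\big(1+x,\ \mu(x-\vartheta)\big)+\alpha_1\sigma_1\big(1+x+O(\mu)\big)(1,-1)+O(1/L), \tag{5.3}
$$
and $y'=O(\mu)$. At $s=0$ and $a=0$ this gives
$$
\frac{y\cdot\hat G}\mu=x-\vartheta-\frac{z-1}{z+1}(1+x)+o(1)=\frac{1-\vartheta}{z+1}+o(1).
$$
The left side is an affine function of $\vartheta$. Choose its zero, which is $\vartheta=1+o(1)$. By Proposition 4.3(4), it depends continuously on $z$.

*Choice of $z$.* By (5.3), the limiting equation for the third wave is
$$
\big((1+x)^2\sigma_u\big)_u=(1-x)\sigma,\qquad x=ze^u . \tag{5.4}
$$
The function $\xi=(1+x)\sigma$ satisfies
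$$
\xi_{uu}=\frac{1+x^2}{(1+x)^2}\,\xi .
$$
The coefficient lies in $[\frac12,1]$. So the solution decaying at $-\infty$ is positive, with $2^{-1/2}\le\xi_u/\xi\le1$, and Lemma 5.1 applies.

Consider
$$
R=(1+x)^2\frac{\sigma_u}\sigma=(1+x)^2\Big(\frac{\xi_u}\xi-\frac x{1+x}\Big)
$$
as a function of $x$. It does not depend on $z$. We have $0<R(1)\le2$. Also $R_u=1-x-R^2/(1+x)^2\le1-x$, so
$$
R(5)\le2+\int_1^5\frac{1-x}x\,dx=\log5-2<0 .
$$
Thus $\sigma_3'(0)$ at $a=0$ is positive for $z=1$ and negative for $z=5$. By continuity we can fix $z$ so that, exactly,
$$
y(0)\cdot\hat G(0)=0,\qquad \sigma_3'(0)=0\qquad\text{at }a=0. \tag{5.5}
$$

Since $\sigma_3'/\sigma_3=O(\mu)$, equation (5.2) gives $\hat q=-\mu(1+x+o(1))<0$. We may therefore add the third wave with the large amplitude $\alpha_3=L^{20}$.

*The new window.* Constants may now depend on the fixed $\mu$. Let $A_2(s)$ be the deformation at $a=0$ after two waves, multiplied on the right by the original $F(0,0)^{-1}$. The quantities $A_2^{\pm1}$, $A_2'$ and $\hat G'$ are bounded. Up to errors $O(L^{-30})$, in $C^1_s$ for the second formula,
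$$
\begin{aligned}
\nu^+/|\nu|&=A_2(0)^{-T}e_2+L^{20}\mu\vartheta\,y(0)^\perp,\\
A^+(s)&=A_2(s)\big(I+L^{20}(\sigma_3-1)\,d\otimes d^\perp\big)A_2(0)^{-1}.
\end{aligned}
$$
By (5.3) and (5.5), $y(0)^\perp$ is a positive multiple of $\hat G(0)$. So the directions of $\nu^+$ and $G^+(0)$ differ by $O(L^{-20})$, and
$$
|\nu^+|\simeq L^{20}|\nu|,\qquad N^+\simeq L^{10}N .
$$

The interval of length $\tau^+=L^2/N^+$ corresponds to $|s|\le CL^{-8}$. From (5.2) and (5.5),
$$
\sigma_3'=O(s^2),\qquad \sigma_3-1=O(|s|^3).
$$
Hence $|(A^+)'|+|(\hat G^+)'|\le CL^4$ on that interval. For an $L^2$-window, (5.1) allows the bound $N^+/(NL^4)\simeq L^6$. So (5.1) holds when $L$ is large.

The remaining assertions follow by adding the three estimates from Proposition 4.3. ∎

### 5.3. Iteration

*Proof of Theorem 1.2.* Fix $k_0\ge m$ with $1-1/k_0\ge\theta$. Let $N_0^2=g\rho_0'(0)/\rho_0(0)$, and take
$$
M_0=T,\qquad L_0=N_0T .
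$$
The equilibrium $Y_0=0$ has $H=-g\rho_0'\,e_2\otimes e_2\le0$. It is therefore $0$-admissible, of size $M_0$, and it has an $L_0$-window. For large $T$ we have $L_0\ge D(k_0)\log M_0$.

Set $L_{j+1}=L_j^2$. Choose $k_j\uparrow\infty$ so slowly that $D(k_{j+1})\le L_j$, and put $M_{j+1}=M_j^{D(k_j)}$. If $L_j\ge D(k_j)\log M_j$, then
$$
D(k_{j+1})\log M_{j+1}=D(k_{j+1})D(k_j)\log M_j\le L_{j+1}.
$$
Also $\sum_j3/M_j\le6/T\le\delta_1$. So Proposition 5.2 applies indefinitely. It gives solutions $Y_j$ with $|\nu_j|\to\infty$ and $\tau_j\to0$, and
$$
Y_{j+1}-Y_j=Z_j^o+Z_j^r .
$$

The series $\sum Z^r_j$ converges in every $\mathcal X^k$, because $k_j\to\infty$. On each interval $(-\infty,t_1]$ with $t_1<0$, only finitely many $Z_j^o$ are nonzero. Therefore $Y=\lim Y_j$ solves (2.2) on $(-\infty,0)$ and is smooth in space.

For $t\le-T$ we have $Y=\sum Z_j^r$, which gives the decay in (1) for every $k$. The norm of this series in $\mathcal X^m$ is at most $2T^{-2}$. Hence
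$$
\|Y(-T)\|_{H^m_*}\le CT^{\eta-2},
$$
so $\rho(-T)\in\mathcal U_\delta$ for large $T$. By (2.6) and Theorem 1.1(3), the solution lies on $W^u$ at time $-T$. This proves (1).

Summing the Eulerian increments bounds $(\rho-\rho_0,v)$ by $C/T$ in $L^2\cap C^\theta$, uniformly in time. This proves (3) for large $T$.

Finally, along the particle $a=0$ we have $|\nabla\rho|=\rho_0'(0)|\partial_1X|$. By (5.1), for $Y_j$ this quantity is at least $|\nu_j|/2$ at time $-\tau_j$. At that time all $Z_i^o$ with $i\ge j$ vanish, while $\sum_{i\ge j}\nabla Z_i^r\to0$ uniformly as $j\to\infty$. Therefore
$$
\|\nabla\rho(-\tau_j)\|_\infty\to\infty .
$$
The transport estimate for $\nabla\rho$ then forces $\int_{-1}^0\|\nabla v\|_\infty\,dt=\infty$. This proves (2). ∎
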